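\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Cm}{{\mathbb C}}
\newcommand{\Sm}{{\mathbb S}}
\newcommand{\Dc}{{\mathcal D}}
\newcommand{\Ec}{{\mathcal E}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\Rc}{{\mathcal R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Inelastic collisions of solitons for the 3D energy critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study non-radial solutions of the focusing energy critical wave equation in 3-dimensional space which converge, as $t\to+\infty$, to a sum of solitons with distinct velocities. We prove that such a solution radiates in the negative time direction as soon as two of its solitons do not concentrate. The energy $\Ec(R)$ radiated in the region $\{|x|>|t|+R\}$ satisfies
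\[
 \limsup_{R\to+\infty}R^5\,\Ec(R)>0 .
\]
In particular the collision is inelastic. The number of solitons, their velocities and their signs are arbitrary. The profiles may be any stationary solutions with a nonzero $|x|^{-1}$ tail, and no nondegeneracy is assumed. The main ingredient is a proof, by analytic continuation to complex null directions, that the fifth power of a sum of at least two moving Coulomb fields always radiates.
\end{abstract}

\section{Introduction}

\subsection{Background}

This work is about real-valued solutions of
\[
 \partial_t^2u-\Delta u=u^5,\qquad (t,x)\in\Rm\times\Rm^3, \qquad\qquad (CP1)
\]
in the energy space $\mathcal H=\dot H^1\times L^2(\Rm^3)$, with no symmetry assumption. The equation has stationary solutions, among them the ground state $W=(1+|x|^2/3)^{-1/2}$. Their Lorentz transforms are called solitons. It is expected that every bounded solution other than a single soliton loses energy to null infinity, in the future or in the past.

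For radial solutions this was proved by Duyckaerts, Kenig and Merle \cite{dkm}, and it is the heart of their soliton resolution theorem. Shen \cite{shen} showed that the phenomenon is not tied to the pure power. For a large class of critical nonlinearities, the radial solutions which emit nothing in an exterior region $\{|x|>|t|+R\}$ are independent of time. They are labelled by a single characteristic number, the coefficient of $|x|^{-1}$ at infinity.

Two new difficulties appear without symmetry. First, the non-radiative solutions in an exterior region form an infinite-dimensional family (C\^ote--Laurent \cite{cl}), so the question cannot be decided near spatial infinity alone. Second, there is a natural candidate for a counterexample: several solitons with different velocities might collide and separate without any loss, as they do in integrable models. Duyckaerts, Jia, Kenig and Merle \cite{djkm}, who proved the non-radial resolution along a sequence of times, named the exclusion of such collisions as the main remaining challenge. Chen, Holmer and Shen \cite{chs} have recently resolved bounded global solutions along a subsequence of every sequence of times, and classified the solutions with the compactness property. As far as we know, these results do not decide whether a collision radiates.

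The closest earlier result is due to Martel and Merle \cite{mm}. In dimension five they constructed solutions which behave as two ground state solitons in the future, and proved that these solutions radiate in the past. Their theorem leaves out the case of opposite signs and equal scales. Its proof rests on a refined approximate solution and an explicit computation of its tail. In dimension three, multi-solitons without outgoing radiation were constructed by Kadar \cite{kadar}. We know of no inelasticity theorem in this dimension.

\subsection{Basic conceptions}

\paragraph{Notations} Points of space-time are written $X=(t,x)$, with $|X|=|t|+|x|$. The product $X\cdot X'$ of 4-vectors is the Minkowski product of signature $(+,-,-,-)$. We extend it, and the Euclidean product of 3-vectors, bilinearly to complex vectors. We write $\vec u=(u,u_t)$. Solutions belong to $C_t\mathcal H\cap L^5_tL^{10}_x$ on compact time intervals. To a velocity $\ell_j$ with $|\ell_j|<1$ we attach
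\begin{gather*}
 \gamma_j=(1-|\ell_j|^2)^{-1/2},\qquad U_j=\gamma_j(1,\ell_j),\\
 q_j(X)=(U_j\cdot X)^2-X\cdot X,\qquad \kappa_j(\omega)=U_j\cdot(1,\omega).
\end{gather*}
Thus $q_j^{1/2}$ is the distance to the line $\Rm U_j$, measured in its rest frame.

\paragraph{Solitons} A profile is a nonzero solution $Q\in\dot H^1(\Rm^3)$ of $-\Delta Q=Q^5$. Profiles are smooth and satisfy (see \cite[Proposition 3.1]{dkmcompact})
\begin{equation}\label{decayQ}
 |Q(x)|\lesssim\langle x\rangle^{-1},\qquad|\nabla Q(x)|\lesssim\langle x\rangle^{-2}.
\end{equation}
Following \cite{shen}, we call
\[
 \alpha(Q)=\lim_{|x|\to\infty}|x|Q(x)=\frac1{4\pi}\int_{\Rm^3}Q^5dx
\]
the characteristic number of $Q$. For instance $\alpha(\pm W)=\pm\sqrt3$. Given a profile $Q_j$ and a velocity $\ell_j$, the corresponding soliton is $Q^j(t,x)=Q_j(S_j(x-t\ell_j))$, where $S_j$ stretches the direction of $\ell_j$ by the factor $\gamma_j$.

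\paragraph{Multi-solitons} A solution $u$ on $[T_0,+\infty)$ is a multi-soliton if there are profiles $Q_1,\dots,Q_J$, pairwise distinct velocities $\ell_1,\dots,\ell_J$, scales $\lambda_j(t)>0$ and centres $x_j(t)$ such that
\begin{equation}\label{multi}
 \lim_{t\to+\infty}\Big\|\vec u(t)-\sum_{j=1}^J\big(\lambda_j^{-1/2}Q^j,\lambda_j^{-3/2}\partial_tQ^j\big)\Big(0,\frac{\cdot-x_j}{\lambda_j}\Big)\Big\|_{\mathcal H}=0,
\end{equation}
and, for some $\beta\in(0,1)$ and all large $t$,
\begin{equation}\label{param}
 \lambda_j(t)+|x_j(t)-t\ell_j|\lesssim t^\beta .
\end{equation}
No rate is assumed in \eqref{multi}, and the scales need not converge. The characteristic number of the $j$-th soliton at time $t$ is $\alpha_j(t)=\lambda_j(t)^{1/2}\alpha(Q_j)$.

\paragraph{Radiated energy} Let $\Dc_R=\{(t,x):t+|x|>R\}$. When $R$ is large, the small data theory and finite speed of propagation extend $u$ to all of $\Dc_R$, even if $u$ blows up in the past. The energy radiated in the negative time direction is
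\[
 \Ec(R)=\lim_{t\to-\infty}\int_{|x|>|t|+R}|\nabla_{t,x}u(t,x)|^2dx .
\]

\paragraph{Test waves} For $G\in C_c^\infty(\Rm\times\Sm^2)$ we define the free wave
\[
 \Pc G(t,x)=\int_{\Sm^2}G(t-x\cdot\omega,\omega)\,d\omega .
\]
A test wave is a function $\partial_t\Pc G$ with $G\in C_c^\infty((0,\infty)\times\Sm^2)$.

\subsection{Goal and main results}

Our goal is to show that solitons with different velocities cannot coexist in a non-radiative solution.

\begin{theorem}[Inelasticity]\label{main}
Let $u$ be a multi-soliton. Assume that for each $j$, either $\alpha(Q_j)\ne0$ or $\lambda_j$ is bounded. If at least two of the functions $\alpha_j(t)$ do not tend to zero as $t\to+\infty$, then
\[
 \limsup_{R\to+\infty}R^5\Ec(R)>0 .
\]
\end{theorem}

\noindent If $u$ is global and $u(-t,x)$ is also a multi-soliton, then $\Ec$ vanishes. This gives

\begin{corollary}[No elastic collision]
Let $u$ be a global solution which, as $t\to+\infty$, is a multi-soliton made of $J\ge2$ ground states of arbitrary signs, or of any profiles with nonzero characteristic numbers. Assume that at least two of the scales do not tend to zero. Then $u$ is not a multi-soliton as $t\to-\infty$, for any choice of profiles and parameters.
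\end{corollary}

\begin{remark}
The power of $R$ is the one found in \cite{mm} in dimension five. Here the conclusion holds for every solution satisfying \eqref{multi} and \eqref{param}, and no configuration of velocities or signs is exceptional.
\end{remark}

\begin{remark}
Theorem \ref{main} falls short of a classification of all non-radiative solutions. It does not cover several solitons sharing one velocity, nor parameters violating \eqref{param}. It also leaves open the case in which at most one $\alpha_j(t)$ stays away from zero, because the other solitons concentrate or have profiles with $\alpha(Q_j)=0$.
\end{remark}

\noindent The source of the radiation is described by the next result, which involves no nonlinear dynamics.

\begin{theorem}[Radiation of Coulomb fields]\label{coulomb}
Let $\ell_1,\dots,\ell_J$ be distinct velocities and let
\[
 h=\sum_{j=1}^Jc_j\,q_j^{-1/2},
\]
where at least two of the real numbers $c_j$ are nonzero. For every integer $N\ge5$ there is a test wave $\phi$, vanishing to order $N$ on each line $\Rm U_j$, such that
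\[
 \int_{\Rm^4}h^5\phi\,dX\ne0 .
\]
\end{theorem}

\subsection{Ideas and main tools}

If $u$ does not radiate, then $u^5$ is orthogonal to all test waves supported far from the origin. We use this fact twice. It first forces the numbers $\alpha_j(t)$ to converge, so that $u$ looks like a field $h$ at large scales. We then apply it to test waves which vanish to high order on the lines $\Rm U_j$. Such waves do not feel the cores of the solitons, so we need neither modulation equations nor spectral information. Only the integral of $h^5\phi$ survives, and Theorem \ref{coulomb} gives a contradiction.

To prove Theorem \ref{coulomb} we turn the vanishing of all these integrals into an elliptic equation on the sphere of null directions, and continue that equation to complex directions. It forbids a square root singularity on the curve $U_1\cdot n=0$. The coefficient of this singularity is a period on a conic. Further continuation isolates the interaction of just two solitons, which is explicit and nonzero. The residues, variations and pinches used here are classical tools of Landau and Leray; see Pham \cite{pham}. The idea of detecting inelasticity in a distant exterior region comes from \cite{mm}.

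\subsection{Structure of this work}

Section 2 collects preliminary results. Section 3 contains pointwise estimates valid for every multi-soliton. In Section 4 we deduce Theorem \ref{main} from Theorem \ref{coulomb}, which is proved in Section 5.

\section{Preliminary Results}

\subsection{Strichartz estimates and traces}

Given a graph $t=\varphi(y)$ with $|\nabla\varphi|\le1$, we write
\[
 \bar v(y)=v(\varphi(y),y),\qquad e_\varphi(v)=\tfrac12|\nabla\bar v|^2+\tfrac12(1-|\nabla\varphi|^2)\,(\overline{v_t})^2 .
\]
The energy inequality, Sobolev's inequality and the Strichartz estimates \cite{gv} give
\begin{equation}\label{strichartz}
 \|e_\varphi(v)\|_{L^1}^{1/2}+\|\bar v\|_{L^6}+\|v\|_{L^5L^{10}}\lesssim\|\vec v(t_0)\|_{\mathcal H}+\|(\partial_t^2-\Delta)v\|_{L^1L^2},
\end{equation}
uniformly in $\varphi$. By density, $\bar v\in L^6$ depends continuously on the graph. In particular, an almost everywhere bound of $v$ by a continuous function passes to every trace. If $u$ solves (CP1) with energy $E(u)$, and $\varphi$ takes its values in a compact subset of the lifespan, then
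\begin{equation}\label{flux}
 \int_{\Rm^3}\Big(e_\varphi(u)-\tfrac16\bar u^6\Big)dy=E(u).
\end{equation}
We freely use the small data theory, continuous dependence and finite speed of propagation for (CP1); see \cite{km}. A \emph{null surface} will mean a forward light cone $t=t_0+|y-x_0|$ or a null plane $t=s+y\cdot\omega$.

\subsection{Radiation fields of free waves}

Up to constants and a reflection, $\Pc$ is the inverse of Friedlander's radiation field map; see \cite{lsw}. Plancherel's theorem gives
\[
 \|\nabla_{t,x}\Pc G(t)\|_{L^2}\simeq\|G\|_{L^2(\Rm\times\Sm^2)}.
\]
If $G$ is supported in $s_0\le s\le s_1$, then $\Pc G$ is supported in $\{t+|x|\ge s_0,\ t-|x|\le s_1\}$.

We identify functions on $\Sm^2$ with homogeneous functions on the future null cone by setting $n=(1,\omega)$. The integral over $\Sm^2$ of a function of degree $-2$ is Lorentz invariant. Hence $\Pc$ commutes with the Lorentz group, once $G(s,n)$ is extended as a function of degree $-2$ in $(s,n)$. The test waves are exactly the functions $\Pc G$ with $G\in C_c^\infty((0,\infty)\times\Sm^2)$ and $\int G\,ds\equiv0$. This class is therefore preserved by the Lorentz group and by its generators.

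\subsection{Technical lemma}

\begin{lemma}\label{ridge}
Let the velocities $\ell_j$ be distinct, and let $f_j$ be measurable functions on $(0,\infty)$ with $|f_j(\tau)|\lesssim1+\tau$. If
\[
 \sum_j\frac{f_j(s/\kappa_j(\omega))}{\kappa_j(\omega)}=a(\omega)\qquad\hbox{for almost all } s>0,\ \omega\in\Sm^2,
\]
then each $f_j$ is a constant, and these constants are determined by $a$.
\end{lemma}
\begin{proof}
Let $K_j$ be holomorphic in the right half-plane, with $\sum_jK_j(U_j\cdot\xi)=0$ on the future null cone. We claim that each $K_j$ is a polynomial. Choose $n=(1,\omega)$ outside all the planes $\mathrm{span}(U_j,U_k)$. Let $m=(0,e+ie')$, where $(\omega,e,e')$ is an orthonormal basis. The plane $\mathrm{span}_\Cm(n,m)$ lies in the complex null cone, so the identity holds on it near $n$.

The forms $\xi\mapsto U_j\cdot\xi$ are pairwise non-proportional on this plane. Indeed, otherwise the real vector $U_j/\kappa_j-U_k/\kappa_k$ would be orthogonal to $n$, $m$ and $\bar m$, hence parallel to $n$. Differentiating once along the kernel of each form with $k\neq j$ gives $K_j^{(J-1)}=0$, as claimed.

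Now let $L_j$ be the Laplace transform of $f_j$. The hypothesis says that $\sum_jL_j(\sigma\kappa_j)=a/\sigma$ for $\sigma>0$. So the claim applies to $K_j=(zL_j)'$. Since $zL_j(z)$ is bounded for $z\ge1$, it is constant, and so is $f_j$. If $a=0$, the claim applies to $L_j=f_j/z$ itself and gives $f_j=0$.
\end{proof}

\section{Decay of Multi-solitons}

In this section $u$ is an arbitrary multi-soliton.

\subsection{Energy on null surfaces}

\paragraph{Local convergence} Let $t_n\to+\infty$ and $\lambda_n=\lambda_j(t_n)$. By \eqref{multi}, \eqref{param}, finite speed of propagation and continuous dependence,
\begin{equation}\label{local}
 \lambda_n^{1/2}u(t_n+\lambda_nt,\,x_j(t_n)+\lambda_nx)\longrightarrow Q^j
\end{equation}
locally in the energy norm and in $L^5L^{10}$. By \eqref{strichartz}, the traces in $L^6$ and the densities $e_\varphi$ in $L^1$ also converge locally, uniformly with respect to the graph.

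It follows from \eqref{local} that $\lambda_j$ and $x_j-t\ell_j$ change by $o(\lambda_j(t))$ over a time interval of length $\lambda_j(t)$. After interpolation we may thus assume that the parameters are $C^1$, with $\lambda_j'\to0$ and $x_j'\to\ell_j$. We increase $T_0$ and extend the parameters by constants for $t<T_0$, so that $|\lambda_j'|+|x_j'|\le v<1$ almost everywhere. Put
\[
 d_j(X)=\lambda_j(t)+|x-x_j(t)|,\qquad d=\min_jd_j .
\]
A graph $t=\varphi(y)$ with $|\nabla\varphi|\le1$ meets the curve $x=x_j(t)$ at exactly one \emph{crossing point} $(t_j,y_j)$. On the graph we have
\begin{equation}\label{dj}
 d_j\simeq\lambda_j(t_j)+|y-y_j| .
\end{equation}
For a large parameter $L$ we let $B_j=\{|y-y_j|\le L\lambda_j(t_j)\}$ and $O=\Rm^3\setminus\bigcup_jB_j$.

\begin{lemma}\label{trace}
The norms $\|\bar u\|_{L^6(\Rm^3)}$ are uniformly bounded over the null surfaces $\Sigma\subset\Dc_\rho$ when $\rho$ is large. Moreover
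\[
 \limsup_{\rho\to\infty}\ \sup_{\Sigma\subset\Dc_\rho}\|\bar u\|_{L^6(O)}\lesssim L^{-1/2}.
\]
\end{lemma}
\begin{proof}
Let $\Sigma$ be the graph of $\varphi$. Fix a large $T_1$. For $T\ge T_1$ consider the graph of $\varphi_T=\max(T_1,\min(\varphi,T))$, with its own crossing points and sets $B_j$, $O$. The velocities are distinct and $|t_j-t_k|\le|y_j-y_k|$, so $|y_j-y_k|\gtrsim\max(t_j,t_k)$ for $j\ne k$. Hence the doubled balls $2B_j$ are disjoint. Extension into each ball by reflection gives $\|f\|_{L^6(O)}\le C\|\nabla f\|_{L^2(O)}$ for $f\in\dot H^1$, with an absolute constant.

By \eqref{multi} we have $E(u)=\sum_jE(Q^j)$. The identity \eqref{flux} applies to $u$ and to each $Q^j$. By \eqref{local} and \eqref{decayQ}, the part of the integral \eqref{flux} over $B_j$ equals $E(Q^j)+O(L^{-1})+o(1)$. Here $o(1)$ refers to $T_1\to\infty$ and is uniform in $\Sigma$ and $T$. Therefore $z(T)=\|\bar u\|_{L^6(O)}$ satisfies
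\[
 z(T)^2\lesssim z(T)^6+L^{-1}+o(1).
\]
The function $z$ is continuous, and $z(T_1)\lesssim L^{-1/2}+o(1)$ by \eqref{multi}. So the same bound holds for every $T$.

Letting $T\to\infty$ takes care of $\Sigma\cap\{t\ge T_1\}$. In $\Dc_\rho\cap\{t\le T_1\}$, the solution coincides with one whose norm tends to zero as $\rho\to\infty$, and we use \eqref{strichartz}. Finally the norms over the balls $B_j$ are bounded by \eqref{local}.
\end{proof}

\subsection{Pointwise estimates}

For $t\ge T_0$ define
\[
 \Lambda(t)=\sup_{t'\ge T_0}\ \max_j\lambda_j(t')\min\{1,(t/t')^\beta\},\qquad M=\Lambda^{1/2}.
\]
Then $\Lambda$ is nondecreasing, $\Lambda(t)/t^\beta$ is nonincreasing, and $\lambda_j\le\Lambda\lesssim t^\beta$. We also introduce the advanced Duhamel operator
\[
 \mathbf Kf(t,x)=\frac1{4\pi}\int_{\Rm^3}\frac{f(t+|y-x|,y)}{|y-x|}\,dy .
\]
The forward light cone of a point of $\Dc_\rho$ is contained in $\Dc_\rho$.

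\begin{proposition}\label{pointwise}
If $\rho$ is large, then in $\Dc_\rho$ we have
\[
 u=\mathbf K(u^5),\qquad|u|\lesssim d^{-1/2},\qquad|u|\lesssim\Lambda(|X|)^{1/3}d^{-5/6}.
\]
\end{proposition}
\begin{proof}
\emph{Step 1.} Fix a small $\eta>0$. Write $\mathbf K=\mathbf K_0+\mathbf K_1$, where $\mathbf K_0$ is the part with $|y-x|\le\eta d(X)$. H\"older's inequality and Lemma \ref{trace} give $\mathbf K_1|u|^5\lesssim_\eta d^{-1/2}$. By the Strichartz estimates $\mathbf K_0|u|^5$ is locally integrable.

For $t<T$, Duhamel's formula reads $u=v_T+\mathbf K(1_{t<T}u^5)$, where $v_T$ is the free wave with data $\vec u(T)$ at time $T$. By the strong Huygens principle, the values of $v_T$ on a compact set depend only on $\vec u(T)$ in a region $|x|\ge T-C$. So $v_T\to0$ locally by \eqref{multi}, and $u=\mathbf K(u^5)$.

\emph{Step 2.} Let $\delta>0$. If $\eta$ is small and then $\rho$ is large, $u$ coincides on each set
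\[
 \{X':|X'-X|\le10\eta d(X)\}\cap\Dc_\rho,\qquad X\in\Dc_\rho,
\]
with a solution of norm at most $\delta$. For $t\geq T_1$, with $T_1$ large, this follows from \eqref{multi} and \eqref{decayQ}. For $t\le T_1$ it follows from the smallness of the exterior solution. Note that $d$ is Lipschitz, hence nearly constant on these sets.

Consider the positive operator $\mathbf Af=\mathbf K_0(u^4f)$. By Hardy's inequality and \eqref{strichartz}, the integral of $\bar u^4/|y-x|$ over $|y-x|\le\eta d(X)$ is $O(\delta^4)$. Thus $\mathbf A(d^{-1/2})\le\frac12d^{-1/2}$. By the Strichartz estimates, $\mathbf A$ also has norm at most $1/2$ for the norm
\[
 \sup_{X\in\Dc_\rho}\|f\|_{L^5L^{10}(\{|X'-X|\le\eta d(X)\}\cap\Dc_\rho)},
\]
which is finite for $f=|u|$. Iterating $|u|\le C_\eta d^{-1/2}+\mathbf A|u|$, we obtain $|u|\lesssim d^{-1/2}$.

\emph{Step 3.} Let $w=\Lambda(|X|)^{1/3}d^{-5/6}$ and $w_\eps=w+\eps d^{-1/2}$. By Step 2, $N_\eps=\sup_{\Dc_\rho}|u|/w_\eps$ is finite. On the forward cone of $X$ we have
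\begin{equation}\label{weight}
 \int|y-x|^{-2}\,d^{-1}w_\eps^2\,dy\lesssim w_\eps(X)^2 .
\end{equation}
To see this, use \eqref{dj} and the elementary bound
\[
 \int|y-x|^{-2}(\lambda+|y-y_j|)^{-k}dy\lesssim(\lambda+|x-y_j|)^{1-k},\qquad k=2,\ 8/3 .
\]
This handles the term $\eps d^{-1/2}$, and also the term $w$ at points $X'$ with $|X'|\le C|X|$. At the remaining points of the cone, $d\simeq|y-x|\simeq|X'|$ and $\Lambda(|X'|)\le\Lambda(|X|)|X'|/|X|$. Their contribution is $O(\Lambda(|X|)^{2/3}|X|^{-5/3})$, which suffices because $d(X)\lesssim|X|$.

Now estimate $\mathbf K|u|^5(X)$. By Step 2, the ball $B_j$ contributes at most $C_L\lambda_j(t_j)^{1/2}/d_j(X)$. This is $O_L(w(X))$, since $\lambda_j(t_j)\lesssim d_j(X)$ and $t_j\lesssim|X|$. By the Cauchy--Schwarz inequality and \eqref{weight}, the set $O$ contributes at most
\[
 \|\bar u\|_{L^6(O)}^3\Big(\int|y-x|^{-2}\bar u^4dy\Big)^{1/2}\lesssim\|\bar u\|_{L^6(O)}^3\,N_\eps w_\eps(X).
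\]
Taking $L$ and then $\rho$ large, Lemma \ref{trace} gives $N_\eps\le C_L+N_\eps/2$. We conclude by letting $\eps\to0$.
\end{proof}

\begin{lemma}\label{mass}
Fix $K\ge1$. Consider null surfaces $\Sigma\subset\Dc_{\rho/K}$ whose crossing points lie in $\{|X|\le K\rho/2\}$. If $\Sigma$ is a cone, assume that its vertex is at distance at least $\rho/K$ from these points. Put $\omega_j=\nabla\varphi(y_j)$. Then, uniformly as $\rho\to\infty$ and afterwards $L\to\infty$,
\[
 \int_{B_j}\bar u^5dy=\frac{4\pi\alpha_j(t_j)}{\kappa_j(\omega_j)}+o(M(\rho)),\qquad\int_{O\cap\{|X|\le K\rho\}}|\bar u|^5dy=o(M(\rho)).
\]
\end{lemma}
\begin{proof}
At the scale $\lambda_j(t_j)$, the surface converges near its crossing point to a null plane of slope $\omega_j$. A linear change of variables shows that the integral of $(Q^j)^5$ over such a plane is $4\pi\alpha(Q_j)/\kappa_j(\omega_j)$. So the first formula follows from \eqref{local}.

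For the second, write $\Lambda=\Lambda(\rho)$ and split the integral at $d=K'\Lambda$. By H\"older's inequality and Proposition \ref{pointwise}, the two parts are bounded by multiples of
\[
 \|\bar u\|_{L^6(O)}^5(K'\Lambda)^{1/2}\qquad\hbox{and}\qquad\Lambda^{5/3}(K'\Lambda)^{-7/6}.
\]
We take $K'$ large and apply Lemma \ref{trace}.
\end{proof}

\section{Non-radiative Multi-solitons}

In this section $u$ is a multi-soliton such that, for each $j$, either $\alpha(Q_j)\ne0$ or $\lambda_j$ is bounded. We assume that
\begin{equation}\label{norad}
 \Ec(R)=o(R^{-5}),\qquad R\to+\infty .
\end{equation}

\subsection{The characteristic numbers}

\begin{lemma}\label{orth}
If $R$ is large and $G\in C_c^\infty((R,\infty)\times\Sm^2)$, then
\[
 \Big|\int u^5\,\partial_t\Pc G\,dX\Big|\lesssim\Ec(R)^{1/2}\|G\|_{L^2}.
\]
\end{lemma}
\begin{proof}
The wave $\Pc G$ is supported in $\Dc_R\cap\{|x|\ge t-C\}$. There $u^5\in L^1L^2$ by Proposition \ref{pointwise}. We have
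\[
 \frac d{dt}\int\nabla_{t,x}u\cdot\nabla_{t,x}\Pc G\,dx=\int u^5\partial_t\Pc G\,dx,
\]
where the product on the left is Euclidean. The integral on the left tends to zero as $t\to+\infty$, by \eqref{multi}. As $t\to-\infty$ it is bounded by $C\Ec(R)^{1/2}\|G\|_{L^2}+o(1)$.
\end{proof}

\begin{proposition}\label{converge}
The scales $\lambda_j$ are bounded, and each $\alpha_j(t)$ has a limit $c_j$ as $t\to+\infty$.
\end{proposition}
\begin{proof}
\emph{Step 1.} Let $t_j(s,\omega)$ be the crossing times of the plane $t=s+y\cdot\omega$, and put
\[
 g(s,\omega)=\sum_j\frac{\alpha_j(t_j(s,\omega))}{\kappa_j(\omega)}.
\]
Fix a large $K$. For dyadic $\rho$ and $s\in[\rho,4\rho]$, let $\Rc_\rho(s,\omega)$ be the integral of $\bar u^5\,dy$ over the part of this plane where $|X|\le K\rho$. By Lemma \ref{mass}, uniformly in $s$ and $\omega$,
\begin{equation}\label{Rg}
 \Rc_\rho=4\pi g+o(M(\rho)).
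\end{equation}
On the set $\Dc_{\rho/2}\cap\{|X|>K\rho,\ t-|x|\le4\rho\}$ we have $d\gtrsim|X|$. By Proposition \ref{pointwise} and $\beta<1$, the $L^1L^2$ norm of $u^5$ on this set is $O((\Lambda(\rho)/\rho)^{5/3})$. Lemma \ref{orth}, applied to all $G$ supported in $\rho<s<4\rho$, then gives
\[
 \|\partial_s\Rc_\rho\|_{L^2([\rho,4\rho]\times\Sm^2)}\lesssim\Ec(\rho)^{1/2}+(\Lambda(\rho)/\rho)^{5/3}\lesssim M(\rho)\rho^{-1/2-\delta},
\]
where $\delta=7(1-\beta)/6$. The pointwise bound also gives $|\Rc_{2\rho}-\Rc_\rho|\lesssim M(\rho)\rho^{-\delta}$ at $s=2\rho$. Hence
\[
 \|\Rc_{2\rho}(2\rho,\cdot)-\Rc_\rho(\rho,\cdot)\|_{L^2}\lesssim M(\rho)\rho^{-\delta}.
\]
Since $M$ is nondecreasing, summation shows that $\Rc_\rho(\rho,\cdot)/(4\pi M(\rho))$ converges in $L^2(\Sm^2)$ to some function $a$, and that $a=0$ if $M$ is unbounded. Together with \eqref{Rg} and the bound on $\partial_s\Rc_\rho$, this yields for every $K'>1$
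\begin{equation}\label{gconv}
 \lim_{t\to+\infty}\Big\|\sup_{t/K'\le s\le K't}\Big|\frac{g(s,\cdot)}{M(t)}-a\Big|\Big\|_{L^2(\Sm^2)}=0 .
\end{equation}

\emph{Step 2.} Let $t_n\to+\infty$ and $f_{j,n}(\tau)=\alpha_j(t_n\tau)/M(t_n)$. These functions are $O(1+\tau)$. Along a subsequence they have weak-$*$ limits $f_j$ on bounded intervals. We have
\[
 t_j(t_ns,\omega)/t_n\to\gamma_js/\kappa_j(\omega)\qquad\hbox{locally in } C^1 .
\]
So \eqref{gconv} gives $\sum_jf_j(\gamma_js/\kappa_j)/\kappa_j=a$. By Lemma \ref{ridge} the $f_j$ are constants, determined by $a$.

Fix $k$ and use \eqref{gconv} with $s=t_n-x_k(t_n)\cdot\omega$. For this choice $t_k(s,\omega)=t_n$. For $j\ne k$, the ratio $t_j(s,\omega)/t_n$ converges in $C^1(\Sm^2)$ to
\[
 (1-\ell_k\cdot\omega)/(1-\ell_j\cdot\omega).
\]
This function is analytic and not constant, so its gradient is nonzero almost everywhere. A local change of variables shows that $f_{j,n}(t_j/t_n)$ converges weakly on $\Sm^2$ to $f_j$. Integrating over $\Sm^2$, we find $f_{k,n}(1)\to f_k$. As the sequence was arbitrary, $\alpha_k(t)/M(t)\to f_k$.

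\emph{Step 3.} Suppose that $M$ is unbounded. Then $a=0$, so all $f_k$ vanish. By our assumption on the profiles, $\lambda_k(t)=o(\Lambda(t))$ for every $k$. The definition of $\Lambda$ then gives $\Lambda(t)\le C+\Lambda(t)/2$, a contradiction. So $M$ has a finite limit, and the result follows.
\end{proof}

\subsection{The far field}

\begin{proposition}\label{far}
In $\Dc_R$, for large $R$, we have $|u|\lesssim\min(d^{-1/2},d^{-1})$. If $X\in\Dc_0$ is not on any of the lines $\Rm U_j$, then
\[
 \lim_{\rho\to\infty}\rho u(\rho X)=h(X)=\sum_jc_jq_j(X)^{-1/2}.
\]
\end{proposition}
\begin{proof}
Now $\Lambda$ is bounded, so $|u|^5\lesssim\min(d^{-5/2},d^{-25/6})$. Inserting this in $u=\mathbf K(u^5)$ and using \eqref{dj} gives $|u|\lesssim d^{-1}$.

The forward cone of $X$ meets $\Rm U_j$ at $Z_j=\tau U_j$, where $\tau=U_j\cdot X+q_j(X)^{1/2}>0$. Write $Z_j-X=r_j(1,\omega_j)$. Then $r_j\kappa_j(\omega_j)=q_j(X)^{1/2}$.

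On the forward cone of $\rho X$, the crossing points are $\rho Z_j+o(\rho)$. Outside their $c\rho$-neighbourhoods, with $c$ small and fixed, we have $|u|\lesssim(\rho+|y|)^{-1}$. That part contributes $O(\rho^{-2})$ to $\rho\mathbf K(u^5)(\rho X)$. By Lemma \ref{mass}, the $j$-th neighbourhood contributes $c_j/(r_j\kappa_j(\omega_j))+o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Suppose that \eqref{norad} holds. By Proposition \ref{converge} and the hypothesis, at least two of the limits $c_j$ are nonzero. Fix $N\ge5$ with $N(1-\beta)>2$. Let $\phi=\partial_t\Pc G$ be given by Theorem \ref{coulomb}, with $G$ supported in $s>s_0>0$. Lemma \ref{orth}, applied to $\rho G(s/\rho,\omega)$, gives
\begin{equation}\label{limit}
 \Big|\int(\rho u(\rho X))^5\phi(X)\,dX\Big|\lesssim\rho^{5/2}\Ec(s_0\rho)^{1/2}\longrightarrow0 .
\end{equation}

The support of $\phi$ meets each line $\Rm U_j$ in a compact subset of $\{t>0\}$. Consider the tubes of radius $C\rho^{\beta-1}$ around the lines, with $C$ large. By Proposition \ref{far}, $\int|u(t,x)|^5dx$ is bounded for large $t$. Since $\phi$ vanishes to order $N$ on the lines, the tubes contribute $O(\rho^{2-N(1-\beta)})=o(1)$ to the integral in \eqref{limit}.

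Outside the tubes, \eqref{param} and Proposition \ref{far} bound the integrand by a multiple of $\langle X\rangle^{-5}$. By dominated convergence, the integral tends to $\int h^5\phi\,dX\ne0$. This contradicts \eqref{limit}. \qed

\section{Radiation of Coulomb Fields}

We prove Theorem \ref{coulomb} by contradiction. Assume that $\int h^5\phi=0$ for all test waves vanishing to order $N$ on the lines. This assumption is Lorentz invariant. After a boost, a rotation and a relabelling, we have $c_1\ne0$,
\[
 U_1=(\cosh\chi,\sinh\chi,0,0),\qquad|\ell_j|<|\ell_1|\quad\hbox{for } j\in\mathcal J:=\{j\ge2:c_j\ne0\}.
\]
The set $\mathcal J$ is not empty. We write $h=c_1q_1^{-1/2}+b$.

\subsection{An elliptic equation on the sphere}

Let $\Delta_j$ be the sum of the squares of the three standard generators of rotations in the rest frame of $U_j$. Put
\[
 \Pi_j=\prod_{l=0}^{N_j-1}\big(\Delta_j+l(l+1)\big),\qquad N_j=N+2\sum_{k>j}N_k,\qquad D=\Pi_J\cdots\Pi_1 .
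\]
The operator $\Pi_j$ annihilates polynomials of degree less than $N_j$ in the spatial variables of that frame. So for any smooth $f$, the function $\Pi_jf$ vanishes to order $N_j$ on $\Rm U_j$. The factors applied after $\Pi_j$ have total order $N_j-N$. Hence $Df$ vanishes to order $N$ on all the lines.

Choose $\eta\in C_c^\infty(\Rm)$ with $\eta=1$ on $[-1,1]$ and $\int_0^\infty s\eta\,ds=0$. Let $\psi\in C^\infty(\Sm^2)$, regarded as a function of degree $-3$ on the null cone, and set
\[
 \Phi=D\Pc\big(s_+\eta(s)\psi(\omega)\big).
\]
This function is bounded, and it is smooth inside the future light cone. Near the origin it equals
\[
 \Phi_0(X)=\int_{\Sm^2}(n\cdot X)_+\,D\psi\,d\omega,\qquad n=(1,\omega).
\]
Inside the future cone, $\Phi_0$ is linear and vanishes to order $N$ on a line, so it is zero. It is also zero inside the past cone.

The function $2\Phi(X/2)-\Phi(X)$ is a test wave vanishing to order $N$ on the lines. Since $h^5$ has degree $-5$, for small $r>0$ we obtain
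\[
 0=\int_{|X|>r}h^5\big(2\Phi(X/2)-\Phi(X)\big)dX=\int_{r/2<|X|<r}h^5\Phi_0\,dX .
\]
Let $H$ be a smooth function of degree $-5$ on $\Rm^4\setminus\{0\}$ which equals $h^5$ where $X\cdot X\le0$. Define
\[
 A(\xi)=\int_{\Sm^3}H(X)(\xi\cdot X)_+\,dX .
\]
This is a smooth function of degree one on $\Rm^4\setminus\{0\}$. We have shown that $\int_{\Sm^2}A\,D\psi\,d\omega=0$ for every $\psi$. The Lorentz generators are skew-adjoint for this pairing. So on the null cone
\[
 \Pi_1D'A=0,\qquad D'=\Pi_2\cdots\Pi_J .
\]
Thus $D'A$ is a finite sum of spherical harmonics in the rest frame of $U_1$. In other words, it is a polynomial in $n$ divided by a power of $U_1\cdot n$.

For a positively oriented orthonormal basis $(\omega,e,e')$, let $m=(0,e+ie')$ and
\[
 I=\nabla^2A(n)(m,m)=\int_{\Sm^3}h^5(X)\,(m\cdot X)^2\,\delta(n\cdot X)\,dX .
\]
We could replace $H$ by $h^5$ because $X\cdot X\le0$ on $n^\perp$. The plane spanned by $n$ and $m$ is totally null. Hence $I$ depends only on the values of $A$ on the null cone, and $A\mapsto I$ is a Lorentz covariant operator with values in a line bundle over $\Sm^2$. (It is the second power of the Newman--Penrose operator ``eth''.) Consequently,
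\begin{equation}\label{rational}
 D'I\ \hbox{ is rational, with poles only on } U_1\cdot n=0 .
\end{equation}
In a local trivialization over the complex sphere $\{\omega\in\Cm^3:\omega\cdot\omega=1\}$, each $\Delta_j$ has holomorphic coefficients and principal part $\kappa_j^2\Delta_{\Sm^2}$.

\subsection{Continuation to the curve $U_1\cdot n=0$}

Let $n_0=(1,1,0,0)$, and parametrize $n_0^\perp$ by $X_\xi=(\xi_1,\xi_1,\xi_2,\xi_3)$. For a rotation $g$, the value of $I$ at $n=gn_0$ is a constant multiple of
\begin{equation}\label{Ig}
 \int_{|\xi|=1}h(gX_\xi)^5(\xi_2+i\xi_3)^2\,d\xi .
\end{equation}
This formula continues $I$ to complex rotations, as long as no $q_j(gX_\xi)$ with $c_j\ne0$ takes a value in $(-\infty,0]$. We follow the rotations by an imaginary angle:
\[
 g_\vartheta X_\xi=(\xi_1,\ \xi_1\cosh\vartheta-i\xi_2\sinh\vartheta,\ \xi_2\cosh\vartheta+i\xi_1\sinh\vartheta,\ \xi_3).
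\]

\begin{lemma}\label{contour}
If $|\ell_j|\cosh\vartheta<1$ and $\xi\in\Rm^3\setminus\{0\}$, then $q_j(g_\vartheta X_\xi)\notin(-\infty,0]$.
\end{lemma}
\begin{proof}
Write $\ell_j=(l_1,l_2,l_3)$, $a=l_1\xi_1+l_2\xi_2$ and $a'=l_2\xi_1-l_1\xi_2$. Then
\[
 q_j=\tau^2+\xi_2^2+\xi_3^2,\qquad\tau=\gamma_j(\xi_1-a\cosh\vartheta-l_3\xi_3-ia'\sinh\vartheta).
\]
If $q_j\le0$, then $\mathrm{Re}\,\tau=0$ and $(\mathrm{Im}\,\tau)^2\ge\xi_2^2+\xi_3^2$. The first relation gives
\[
 \frac{\xi_1^2}{\cosh^2\vartheta}+a'^2\le(|a|+|l_3\xi_3|)^2+a'^2\le|\ell_j|^2|\xi|^2 .
\]
Since $\gamma_j^2|\ell_j|^2\sinh^2\vartheta<1$, the second relation gives $a'^2\ge|\ell_j|^2(\xi_2^2+\xi_3^2)$. We also have $\xi_1^2/\cosh^2\vartheta\ge|\ell_j|^2\xi_1^2$. At least one of the last two inequalities is strict, which is a contradiction.
\end{proof}

Let $\cosh\vartheta_*=1/|\ell_1|$ and $n_*=g_{\vartheta_*}n_0$. Then $U_1\cdot n_*=0$, while $\mathrm{Re}(U_j\cdot n_*)>0$ for $j\in\mathcal J$. After a generic real rotation of the configuration about the $x_1$-axis, we may assume the following.
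\begin{itemize}
 \item[(G1)] $U_j\cdot n_*\ne0$ for all $j\ge2$.
 \item[(G2)] For $j,k\in\mathcal J$, the ratio $(U_j\cdot n_*)/(U_k\cdot n_*)$ is real only if $U_1,U_j,U_k$ are linearly dependent.
\end{itemize}
The first condition is clear. If the second fails, then $\mathrm{span}(U_1,U_j,U_k)$ contains the $x_3$-axis. This cannot happen for two different positions of that axis, since $\ell_j$ would then have the same first component as $\ell_1$.

By Lemma \ref{contour}, both $I$ and the identity \eqref{rational} continue along $0\le\vartheta<\vartheta_*$. Near $n_*$ we use the coordinates $(\eps,\varphi)$. Here $\eps=U_1\cdot n=\cosh\chi-\sinh\chi\cosh\vartheta$, and $\varphi$ is the angle of a further rotation about the $x_1$-axis. With $k=\sinh\chi\sinh\vartheta$, we have $k^2=1-2\eps\cosh\chi+\eps^2$ and
\[
 q_1=\xi_3^2+\eps P,\qquad P=(2\cosh\chi-\eps)\xi_2^2+2ik\xi_1\xi_2+\eps\xi_1^2 .
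\]
We deform the contour in \eqref{Ig} by replacing $\xi_2$ with $\xi_2-i\delta_0\xi_1$, for a small fixed $\delta_0>0$. For small $\eps>0$, the real part of $P$ stays positive during the deformation. The integrand is holomorphic of degree $-3$, so the integral does not change. On the new contour, for all small complex $\eps$ and $\varphi$,
\begin{equation}\label{newcontour}
 \mathrm{Re}\,P\gtrsim\xi_1^2+\xi_2^2,\qquad q_j\notin(-\infty,0]\quad(j\in\mathcal J).
\end{equation}

We now expand $h^5$ in powers of $q_1^{-1/2}$. The part of the contour away from $\xi_3=0$ gives a holomorphic function of $(\eps,\varphi)$. On the rest we normalize $(\xi_1,\xi_2)=(\cos\theta,\sin\theta)$. We are left with integrals
\[
 \int_{-\delta_1}^{\delta_1}(\xi_3^2+\eps P)^{-l/2}f\,d\xi_3,\qquad0\le l\le5,
\]
where $f$ is holomorphic in $(\eps,\varphi)$ and in $|\xi_3|<3\delta_1$.

For odd $l$, expand the even part of $f$ in powers of $\xi_3^2+\eps P$ and integrate term by term. The result is a meromorphic function of $\eps$ plus a holomorphic multiple of $\log\eps$.

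For even $l$, take the average of the two integrals obtained by moving the segment to the upper and to the lower half-circle. The result is a holomorphic function plus $\pi i$ times the difference of the residues at $\xi_3=\pm i\sqrt{\eps P}$. This difference is odd in $\sqrt\eps$. After integration in $\theta$, the two residues contribute equally, because the integrand is even in $\xi$. Therefore
\begin{equation}\label{expansion}
 I=I_0+I_1\log\eps+\mathcal B,
\end{equation}
where $\eps^2I_0$, $I_1$ and $\eps^{3/2}\mathcal B$ are holomorphic near $n_*$.

The term $\mathcal B$ has an intrinsic description. For $U_1\cdot n\ne0$, the equation $q_1=0$ defines a smooth conic $C_n$ in the projective plane $\mathbb P(n^\perp)$. Let $\Omega$ be the standard projective 2-form of that plane, and let $y=m\cdot X$. Up to a nonzero factor, $\mathcal B$ is the integral of the closed form
\begin{equation}\label{form}
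 \varpi[b]=\big(10c_1^2q_1^{-1}b^3+5c_1^4q_1^{-2}b\big)\,y^2\,\Omega
\end{equation}
over a thin tube around the closed curve
\[
 \Gamma\subset C_n:\qquad(\xi_1,\xi_2)=(\cos\theta,\sin\theta),\quad\xi_3=i\sqrt{\eps P},\quad0\le\theta\le2\pi .
\]
We call such an integral a \emph{period}. We call the zeros of $q_j$ on $C_n$, for $j\in\mathcal J$, the \emph{branch points}. A period does not change when the curve is deformed on $C_n$ away from the branch points. It continues analytically in $n$ as long as the curve can be made to follow.

\begin{lemma}\label{vanish}
The period of $\varpi[b]$ along $\Gamma$ vanishes for all $n$ near $n_*$ with $U_1\cdot n\ne0$.
\end{lemma}
\begin{proof}
By \eqref{rational}, $D'I$ contains no half-integer power of $\eps$. So $D'\mathcal B=0$ by \eqref{expansion}. The curve $\eps=0$ is given by $\omega_1=1/|\ell_1|$. It is non-characteristic for $\Delta_{\Sm^2}$, since $1-\omega_1^2\ne0$ there. By (G1) it is non-characteristic for $D'$ at $n_*$. If $\mathcal B$ were nonzero, the highest $\eps$-derivative in $D'$, applied to the lowest half-integer power in $\mathcal B$, would give a term which nothing can cancel.
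\end{proof}

We also record the position of $\Gamma$. As $n\to n_*$, it converges in $C^1$ to a circle $\mathcal C$, described twice, in the projective line $\xi_3=0$. This line joins $n_*$ and $U_1$, which are the two zeros of $P=2\xi_2(\xi_2\cosh\chi+i\xi_1)$ at $\eps=0$ (in the coordinates before the deformation). By \eqref{newcontour}, the quadratic forms $P$ and $q_j$ have winding number zero on the contour. Hence
\begin{equation}\label{separate}
 \mathcal C\ \hbox{separates $n_*$ from $U_1$, and it separates the two zeros of each $q_j$, $j\in\mathcal J$.}
\end{equation}

\subsection{Reduction to one ray of velocities}

We pass to the rest frame of $U_1$. There
\[
 U_j=(\cosh\chi_j,\ e_j\sinh\chi_j),\qquad|e_j|=1,\qquad\sigma_j:=\coth(\chi_j/2)>1 .
\]
The numbers $U_j\cdot n_*$, $j\in\mathcal J$, lie in an open half-plane. We may thus multiply $n_*$ by a scalar so that $n_*=(0,\mathbf a+i\mathbf b)$, with $\mathbf a,\mathbf b$ orthonormal, and so that the following holds. All numbers $e_j\cdot\mathbf b$ with $j\in\mathcal J$ are nonnegative. The set $\mathcal L\subset\mathcal J$ where they vanish is not empty, and $e_j\cdot\mathbf a>0$ for $j\in\mathcal L$. By (G2), the vectors $e_j$ with $j\in\mathcal L$ are all equal. We take this vector as the $x_1$-axis and $\mathbf b$ as the $x_2$-axis. We split $b=b_1+b_2$, where $b_1$ is the sum over $\mathcal L$.

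Consider the null vectors
\[
 n=(1,\ \nu,\ -i(p+p'),\ p-p'),\qquad\nu^2-4pp'=1 .
\]
The conic $C_n$ is parametrized by $z\in\Cm\cup\{\infty\}$:
\[
 X(z)=(\Theta(z),\zeta(z)),\qquad\Theta=\nu+pz+\frac{p'}z,\qquad\zeta=\Big(1,\ \frac i2\big(z+\tfrac1z\big),\ \frac12\big(z-\tfrac1z\big)\Big).
\]
Near $z=0$ and $z=\infty$ we use the representatives $zX(z)$ and $X(z)/z$. On the conic,
\begin{equation}\label{factor}
 q_j=\sinh^2\chi_j\,(\Theta-\sigma_je_j\cdot\zeta)(\Theta-\sigma_j^{-1}e_j\cdot\zeta).
\end{equation}
Let $\mathcal V$ be the connected real surface on which $\nu<-1$ and $p,p'>0$. The direction of $n_*$ is a limit of points of $\mathcal V$ with $\nu\to-\infty$.

\paragraph{Real branch points} On $\mathcal V$, the map $\Theta$ has critical points $\pm z_c$, where $z_c=\sqrt{p'/p}$. Its critical values $\nu\pm\sqrt{\nu^2-1}$ are negative. Each positive value is taken once in $(0,z_c)$ and once in $(z_c,\infty)$. For $j\in\mathcal L$, the branch points are the solutions of $\Theta=\sigma_j^{\pm1}$. They are real and simple. They form a \emph{small group} in $(0,z_c)$ and a \emph{large group} in $(z_c,\infty)$. Each group has a central \emph{gap}, separating the solutions of $\Theta=\sigma_j^{-1}$ from those of $\Theta=\sigma_j$.

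\paragraph{The other branch points} For $j\in\mathcal J\setminus\mathcal L$, the branch points solve $\Theta=v\cdot\zeta$, where $v=\sigma_j^{\pm1}e_j$ has second component $v_2>0$. Taking imaginary parts shows that they never lie on $\Rm\cup\{\infty\}$.

These points are pairwise distinct outside a finite subset of $\overline{\mathcal V}\cap\{p>0\}$. First, a double root for a single $v$ requires $1-2v\cdot\vec n+|v|^2=0$, where $\vec n$ is the spatial part of $n$. This is impossible, as the imaginary part is $2v_2(p+p')$. Next, a common root for $v\ne v'$ satisfies $(v-v')\cdot\zeta(z)=0$, which leaves finitely many non-real $z$. For each of them, the equation $\Theta(z)=v\cdot\zeta(z)$ defines a real line in the space of $(\nu,p,p')$. The direction of this line satisfies $\nu^2<4pp'$, so the line meets the hyperboloid in at most two points.

\begin{lemma}\label{cross}
At points of $\mathcal V$ close to the direction of $n_*$, the curve $\Gamma$ meets $\Rm\cup\{\infty\}$ exactly twice, transversally, and once in each gap.
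\end{lemma}
\begin{proof}
The function $\Theta$ is the quotient of the first two coordinates of $X$. On the line joining $n_*$ and $U_1$ it is a projective coordinate. It equals $0$ at $n_*$, $\infty$ at $U_1$, and $\sigma_j^{\pm1}$ at the zeros of $q_j$ for $j\in\mathcal L$. By \eqref{separate}, $\Theta(\mathcal C)$ is a circle around $0$ which crosses the positive axis between $\sigma_j^{-1}$ and $\sigma_j$ for all $j\in\mathcal L$. The curve $\Theta(\Gamma)$ is $C^1$-close to this circle described twice.

As $\nu\to-\infty$, the critical values tend to $0$ and $-\infty$. So the crossings of the negative axis lie between the critical values, and do not come from real $z$. The two crossings of the positive axis come from real points in the gaps. Between them, $\Theta(\Gamma)$ turns once around exactly one critical value. So they lie on different sheets of $\Theta$, that is, in different gaps.
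\end{proof}

Write $\nu=(\mu+\mu^{-1})/2$, so that the critical values of $\Theta$ are $\mu$ and $\mu^{-1}$. The preimage under $\Theta$ of an arc joining them is a closed curve.

\begin{lemma}\label{variation}
There is $p_0>0$ with the following property. For $p$ near $p_0$ and $\mu<-1$ near $-1$, the period of
\[
 \varpi'=\varpi[b_1+b_2]-\varpi[-b_1+b_2]
\]
along the circle $\Gamma'=\Theta^{-1}([\mu,\mu^{-1}])=\{|z|=z_c\}$ vanishes, for a suitable choice of the square roots.
\end{lemma}
\begin{proof}
Choose $p_0$ so that the non-real branch points are distinct at $(p,p')=(p_0,0)$. Move $n$ in $\mathcal V$ from a point given by Lemma \ref{cross} to a point near $(p_0,0)$, avoiding the finite exceptional set. The branch points stay distinct. They are carried by an isotopy of the $z$-sphere which preserves $\Rm\cup\{\infty\}$, and we let this isotopy carry $\Gamma$. The period remains identically zero by Lemma \ref{vanish} and analytic continuation. The conclusion of Lemma \ref{cross} also remains true.

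For $(p,p')$ near $(p_0,0)$, the small group consists of the points
\[
 z=\frac{p'}{1+\sigma_j^{\pm1}}\,(1+O(p')),\qquad j\in\mathcal L .
\]
All other branch points are simple, depend holomorphically on $(p,p')$, and lie outside a fixed disc $|z|\le r_0$. After a deformation, $\Gamma$ meets this disc in a single arc, which passes through the gap of the small group.

Let $p'$ turn once around $0$. The small group turns once, and nothing happens outside the disc. So $\Gamma$ acquires one circle around the small group where it enters the disc, and one circle with the opposite orientation where it leaves.

For $j\in\mathcal L$, the root $q_j^{1/2}$ is single-valued in the disc cut along the segment joining its two zeros. The arc crosses this segment once. The other roots are single-valued in the whole disc. Thus the two new circles carry opposite determinations of $b_1$ and the same determination of $b_2$. The period along $\Gamma$ is zero both before and after the turn, and the lemma follows.
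\end{proof}

\subsection{The interaction of two solitons}

Let $k\in\mathcal L$ be the index with the largest $\sigma_k$, and write $\sigma=\sigma_k$. In the variable $w=4pz/(\mu-\mu^{-1})$ we have
\[
 \Theta=\nu+\tfrac14(\mu-\mu^{-1})(w+w^{-1}).
\]
If $z$ is small and $\Theta$ is bounded, then $zX(z)$ is close to $\frac12(0,0,i,-1)$. At that point $q_j\ne0$ for $j\in\mathcal J\setminus\mathcal L$. So, starting from Lemma \ref{variation} with $\mu$ close to $-1$, we can increase $p$ to a large value while $\Gamma'$ stays away from the branch points.

We then move $\mu$ through the upper half-plane to $\mu=\sigma+\delta$, with $\delta>0$ small. We keep $\Gamma'$ equal to the preimage of a bounded arc from $\mu$ to $\mu^{-1}$ which avoids the segment $[\sigma^{-1},\sigma]$. Since $p$ is large, the zeros of $q_j$ with $j\notin\mathcal L$ do not interfere. The period of $\varpi'$ along $\Gamma'$ remains zero.

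We choose the final arc to leave $\mu$ horizontally to the right, pass above the segment, and reach $\mu^{-1}$ horizontally from the left. As $\delta\to0$, the curve $\Gamma'$ is pinched by the zeros of $q_k$ at $w=1$ and at $w=-1$. Elsewhere the integrand stays bounded. Near these two points, $\Gamma'$ is given by $w=\pm e^\theta$ with $\theta$ real. By \eqref{factor}, as $(\delta,\theta)\to0$,
\begin{equation}\label{pinch}
 q_k\sim C_0(\delta+C_1\theta^2)\ \ \hbox{near } w=1,\qquad q_k\sim C_0(\sigma^{-2}\delta+C_1\theta^2)\ \ \hbox{near } w=-1 .
\end{equation}
Here $q_k$ is positive, and the constants $C_0,C_1>0$ are the same at both points.

At $\delta=0$ we have $\nu=\coth\chi_k$, that is, $U_k\cdot n=0$. In the rest frame of $U_k$, the vector $n$ is then a spatial null vector. It follows that the restriction of $q_k$ to $n^\perp$ is the square of a linear form, and that this form vanishes at $n$. We draw two conclusions.
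\begin{itemize}
 \item[(i)] On $\Gamma'$, near either pinch, the derivatives of $q_k$ along $n^\perp$ are $O(|\theta|+\delta)$.
 \item[(ii)] The two pinch points and $n$ lie on one projective line.
\end{itemize}
On $n^\perp$ we can factor $X\cdot X=y\tilde y$, where $\tilde y$ is another linear form vanishing at $n$. By (ii), the ratio $y/\tilde y$ takes the same value at the two pinch points. Since $X(z)\cdot X(z)=\Theta^2$, the values of $y^2$ at $w=1$ and $w=-1$ are
\begin{equation}\label{weights}
 C_2\sigma^2\quad\hbox{and}\quad C_2\sigma^{-2},\qquad\hbox{with the same } C_2\ne0 .
\end{equation}

We now evaluate the tube integral by residues in the transversal direction. The double pole in \eqref{form} gives an expression which is linear in $b$ and in its first derivatives along $n^\perp$, with bounded coefficients. By (i) and \eqref{pinch}, it contributes at most a multiple of
\[
 \int_{-1}^1\Big((\delta+\theta^2)^{-1/2}+(|\theta|+\delta)(\delta+\theta^2)^{-3/2}\Big)d\theta\lesssim\delta^{-1/2}.
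\]
The simple pole gives a nonzero multiple of
\[
 \int_{\Gamma'}\big((b_1+b_2)^3-(-b_1+b_2)^3\big)\,y^2\,\frac{dw}w ,
\]
and the factor depends continuously on $n$. All terms of degree at most two in $q_k^{-1/2}$ contribute $O(\delta^{-1/2})$. The only remaining term is $\pm2c_k^3q_k^{-3/2}$. We have
\[
 \int_\Rm(\delta+C_1\theta^2)^{-3/2}d\theta=\frac{2}{\delta\sqrt{C_1}} .
\]
By \eqref{pinch} and \eqref{weights}, the two pinches therefore contribute terms whose moduli are
\[
 (C_3+o(1))\,\sigma^2\,\delta^{-1}\qquad\hbox{and}\qquad(C_3+o(1))\,\delta^{-1},
\]
with the same constant $C_3>0$. Since $\sigma>1$, these terms cannot cancel, whatever their phases. So the period of $\varpi'$ along $\Gamma'$ is unbounded as $\delta\to0$, although it vanishes identically. This contradiction proves Theorem \ref{coulomb}, and completes the proof of Theorem \ref{main}. \qed

\begin{thebibliography}{99}
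\bibitem{chs} X. Chen, J. Holmer and S. Shen. ``Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences.'' \textit{arXiv preprint} 2612.11685.
\bibitem{cl} R. C\^ote and C. Laurent. ``On the set of non radiative solutions for the energy critical wave equation.'' \textit{arXiv preprint} 2406.14932.
\bibitem{djkm} T. Duyckaerts, H. Jia, C. E. Kenig and F. Merle. ``Soliton resolution along a sequence of times for the focusing energy critical wave equation.'' \textit{Geometric and Functional Analysis} 27 (2017): 798--862.
\bibitem{dkm} T. Duyckaerts, C. E. Kenig and F. Merle. ``Classification of radial solutions of the focusing, energy-critical wave equation.'' \textit{Cambridge Journal of Mathematics} 1 (2013): 75--144.
\bibitem{dkmcompact} T. Duyckaerts, C. E. Kenig and F. Merle. ``Solutions of the focusing nonradial critical wave equation with the compactness property.'' \textit{Annali della Scuola Normale Superiore di Pisa, Classe di Scienze} 15 (2016); arXiv 1402.0365.
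\bibitem{gv} J. Ginibre and G. Velo. ``Generalized Strichartz inequalities for the wave equation.'' \textit{Journal of Functional Analysis} 133 (1995): 50--68.
\bibitem{kadar} I. Kadar. ``Construction of multi-soliton solutions for the energy critical wave equation in dimension 3.'' \textit{arXiv preprint} (2024).
\bibitem{km} C. E. Kenig and F. Merle. ``Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation.'' \textit{Acta Mathematica} 201 (2008): 147--212.
\bibitem{lsw} L. Li, R. Shen and L. Wei. ``Explicit formula of radiation fields of free waves with applications on channel of energy.'' \textit{Analysis and PDE} 17 (2024).
\bibitem{mm} Y. Martel and F. Merle. ``Inelasticity of soliton collisions for the 5D energy critical wave equation.'' \textit{Inventiones Mathematicae} 214 (2018): 1267--1363.
\bibitem{pham} F. Pham. \textit{Singularities of Integrals: Homology, Hyperfunctions and Microlocal Analysis.} Springer, 2011.
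\bibitem{shen} R. Shen. ``The radiation theory of radial solutions to 3D energy critical wave equations.'' \textit{arXiv preprint} (December 2022).
\end{thebibliography}
\end{document}
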